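\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb{R}}
\def\cV{\mathcal{V}}
\def\cU{\mathcal{U}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}
\def\il{\int_{-\infty}^0}

\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}{\bf Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Convergence to viscous waves for arbitrarily large data]{Convergence to shock and rarefaction waves of the isentropic Navier--Stokes system for arbitrarily large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time behavior of the one-dimensional isentropic Navier--Stokes system with constant viscosity and pressure $v^{-\gamma}$, $\gamma\geq1$, without any smallness assumption. Whenever the Riemann solution for the far-field states contains no vacuum, every strong solution converges uniformly to the corresponding pattern of shifted viscous shock waves and rarefaction waves. Both the wave strengths and the $H^1$ size of the perturbation are arbitrary. The main estimate is uniform in the viscosity, and it shows that Riemann solutions of any amplitude are stable and unique among vanishing viscosity limits. The proof combines the effective velocity, an energy weighted by the reciprocal of the pressure profile, and a separate shift for each level of that profile.
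\end{abstract}

\subjclass[2020]{35B40, 35L67, 35Q30, 76N06}
\keywords{Compressible Navier--Stokes equations, viscous shock waves, large perturbations, weighted energy estimates, inviscid limit}
\maketitle

\section{Introduction}

We study the isentropic Navier--Stokes system in Lagrangian coordinates,
\begin{equation}\label{ns}
\begin{cases}
v_t-u_x=0,\\
u_t+p(v)_x=\mu\left(\dfrac{u_x}{v}\right)_x,
\end{cases}
\qquad x\in\R,\ t>0.
\end{equation}
Here $v>0$ is the specific volume of a gas, $u$ is its velocity, $\mu>0$ is a constant viscosity, and $p(v)=v^{-\gamma}$ with $\gamma\geq1$. Given far-field states $(v_\pm,u_\pm)$ with $v_\pm>0$, we prescribe data $(v,u)(x,0)=(v_0,u_0)(x)$ such that
\begin{equation}\label{data}
(v_0-v_\pm,u_0-u_\pm)\in L^2(\R_\pm),\qquad (v_{0x},u_{0x})\in L^2(\R),\qquad \inf v_0>0.
\end{equation}
One expects the solution to approach a viscous version of the Riemann solution of the Euler equations with the same far-field states. For convex scalar laws this was proved for large data by Il'in and Oleinik \cite{IO}, using the maximum principle. For \eqref{ns} the question has been pursued since the work of Matsumura and Nishihara \cite{MN85}; see the survey \cite{Mat}. Large data have long been understood when the pattern consists of rarefaction waves \cite{MN92,MN00}. The purpose of this paper is to answer the question when shocks are present, with no restriction on their strength or on the size of the data.

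Two obstacles stand in the way. The classical anti-derivative method uses the compressibility of a shock, but it treats the nonlinearity as an error and therefore needs a small perturbation. The relative entropy method with a weight and a time-dependent shift, developed by Kang and Vasseur \cite{KV1,KV2}, tolerates large perturbations. It leaves unsigned terms in the shock layer, however, and these are absorbed by a Poincar\'e inequality which is effective for weak shocks.

Our method has features in common with the analysis by Li and Wang \cite{LW} of a PDE-ODE chemotaxis system in the half space (see also \cite{JLW}). They handle waves of any amplitude by passing to a logarithmic derivative, weighting the energy with the reciprocal of the density profile, and reading the shift off a flux. System \eqref{ns} has a similar hybrid structure, with the pressure in the role of the cell density. In terms of the effective velocity (cf. \cite{Kanel,BD})
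\begin{equation}\label{h}
h:=u-\mu(\ln v)_x=u+\nu(\ln p(v))_x,\qquad \nu:=\mu/\gamma,
\end{equation}
it reads
\begin{equation}\label{hyb}
v_t=u_x,\qquad h_t=-p(v)_x,
\end{equation}
and the second equation is the Cole--Hopf transform, under $h=-(\ln c)_x$, of the ODE $c_t=p(v)c$. We weight the energy with the reciprocal of the pressure profile.

The new step is to give up the rigidity of the profile. We let its level $q$ move at the shock speed multiplied by $p(v)/q$, the ratio of the actual flux of $h$ to the reference flux. This removes the unsigned hyperbolic terms pointwise. The profile is deformed, but the error caused by the deformation is exactly minus the time derivative of a nonnegative functional. We obtain a Lyapunov identity for all amplitudes and all solutions (Lemma \ref{lem-shock}), which needs neither anti-derivatives nor a Poincar\'e inequality. Moreover, the reference waves of the two families stay on opposite sides of $x=0$, so no interaction terms occur. Shifts depending on space have been used before for planar shocks of scalar equations, where they solve parabolic equations \cite{Good,KVW19}.

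Let us recall what is known about shocks for \eqref{ns}. Stability under small perturbations of zero mass was proved in \cite{MN85} when $\gamma-1$ times the strength is small, and in \cite{MM} for a shock leaving a wall. Mascia and Zumbrun \cite{MZ} reduced stability under small integrable perturbations to a spectral condition, which was examined for strong shocks in \cite{HLZ,BZ}. The restriction on the strength was removed, for small perturbations, by means of the effective velocity \cite{VY,HH}. Small perturbations of composite patterns of weak waves were treated by Kang, Vasseur and Wang \cite{KVW23} and by Han, Kang and Kim \cite{HKK}.

For large perturbations, a special class of data around weak shocks was considered in \cite{WZZ}. The results closest to ours are those of Kang and Vasseur \cite{KV1,KV2,KV3}. They prove contraction estimates for arbitrary perturbations of weak shocks, with a density-dependent viscosity, and deduce the stability of weak Euler shocks among inviscid limits. See \cite{CKV} for small $BV$ solutions, \cite{EEKO} for the isothermal case, and \cite{HL} for an earlier inviscid limit with shock data. Blochas and Cheng \cite{BC} showed that contraction with a rigid shift can fail for strong viscous shocks. Large perturbations are also the subject of the recent preprint \cite{ZZ}, whose hypotheses we have not been able to compare with ours. We know of no earlier result for \eqref{ns} in which both the shock and the perturbation are arbitrary.

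Section 2 describes the waves and states the results. Section 3 contains the proofs.

\section{Preliminaries and main results}

{\bf Notations}. We write $\|\cdot\|$ for the norm of $L^2(\R)$, $p$ for $p(v(x,t))$, and $p_\pm=p(v_\pm)$. We put $\lambda(v)=-\sqrt{-p'(v)}$ and $f(r)=r-1-\ln r\geq0$. The relative energy is
\[
\eta(v,h|\bar v,\bar h):=Q(v|\bar v)+\frac12(h-\bar h)^2,\qquad
Q(v|\bar v):=\int_{\bar v}^v\big(p(\bar v)-p(r)\big)dr\geq0 .
\]
The letter $C$ denotes positive constants depending only on $\gamma$ and $(v_\pm,u_\pm)$.

\subsection{Wave selection}
We assume throughout that
\begin{equation}\label{novac}
u_+-u_-<\int_{v_-}^\infty|\lambda(r)|dr+\int_{v_+}^\infty|\lambda(r)|dr,
\end{equation}
which is no restriction if $\gamma=1$. This is the condition for the Riemann solution $W^R=(v^R,u^R)$ of \eqref{ns} with $\mu=0$ to contain no vacuum (cf. \cite{Sm}). That solution consists of a 1-wave from $(v_-,u_-)$ to a middle state $(v_*,u_*)$, followed by a 2-wave from $(v_*,u_*)$ to $(v_+,u_+)$. Each wave is a shock or a centered rarefaction, and a wave of zero strength is counted as a rarefaction. We set $p_*=p(v_*)$. If the $i$-th wave is a shock, $s_i$ denotes its speed, so that $s_1<0<s_2$. The symmetry
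\begin{equation}\label{refl}
(v,u,h)(x,t)\mapsto(v,-u,-h)(-x,t)
\end{equation}
exchanges the two families, so we only describe the first.

If the 1-wave is a shock, then $p_-<p_*$, and $s:=-s_1$ satisfies
\begin{equation}\label{RH}
u_*-u_-=s(v_*-v_-)=-\frac{p_*-p_-}{s}.
\end{equation}
We use the pressure $q\in[p_-,p_*]$ as a parameter and define
\[
\cV(q)=q^{-1/\gamma},\quad \cU(q)=u_-+s(\cV(q)-v_-),\quad \cH(q)=u_--\frac{q-p_-}{s},\quad m=\cH-\cU .
\]
Let $q_0=(p_-+p_*)/2$.

\begin{lemma}\label{lem-prof}
If the 1-wave is a shock, then
\begin{equation}\label{m}
C^{-1}(q-p_-)(p_*-q)\leq m(q)\leq C(q-p_-)(p_*-q).
\end{equation}
The solution $P$ of
\begin{equation}\label{ode}
\nu P'=P\,m(P),\qquad P(0)=q_0
\end{equation}
increases from $p_-$ to $p_*$. With $(V_1,U_1):=(\cV(P),\cU(P))$, the function $(V_1,U_1)(x-s_1t)$ is a traveling wave of \eqref{ns} joining $(v_-,u_-)$ to $(v_*,u_*)$.
\end{lemma}
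\begin{proof}
We have $m''<0$, and $m(p_-)=m(p_*)=0$ by \eqref{RH}. This gives \eqref{m} and the behavior of $P$. By \eqref{ode}, the effective velocity of $(V_1,U_1)$ is $\cH(P)$. Since $\cU'=s\cV'$ and $s\cH'=-1$, both equations in \eqref{hyb} hold.
\end{proof}

The profile $(V_2,U_2)$ of a 2-shock is obtained from \eqref{refl}. Suppose now that a position $X_i(t)$ is assigned to each shock in $W^R$. We define
\begin{equation}\label{comp}
W^{\rm vis}_X(x,t):=W_1(x,t)+W_2(x,t)-(v_*,u_*),
\end{equation}
where $W_i=(V_i,U_i)(x-X_i(t))$ if the $i$-th wave is a shock, and $W_i$ is the centered rarefaction wave otherwise. Replacing each shock profile by the jump between its end states at $x=X_i(t)$, we obtain a function $W^{\rm inv}_X$. It equals $W^R$ when $X_i(t)=s_it$.

\subsection{Class of solutions and statement of main results}
We say that $(v,u)\in\cS(T)$ if
\[
(v-v_0,u-u_0)\in C([0,T];H^1),\qquad u_{xx}\in L^2((0,T);L^2),\qquad \inf_{x,\,t\leq T}v>0.
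\]
A global strong solution is a solution that belongs to $\cS(T)$ for every $T>0$.

\begin{theorem}\label{thm1}
Let $\gamma\geq1$ and $\mu>0$, and assume \eqref{novac}. For all data satisfying \eqref{data}, system \eqref{ns} has a unique global strong solution, and
\[
\sup_{t\geq0}\big(\|(v,1/v,u)(t)\|_{L^\infty}+\|(v_x,u_x)(t)\|\big)<\infty .
\]
For each shock in $W^R$ there is $X_i\in C^1([0,\infty))$ with $\dot X_i(t)\to s_i$ as $t\to\infty$, such that
\begin{equation}\label{asym}
\sup_{x\in\R}\big|(v,u)(x,t)-W^{\rm vis}_X(x,t)\big|\to0\quad\text{as }t\to\infty .
\end{equation}
\end{theorem}

The estimate behind Theorem \ref{thm1} does not deteriorate as $\mu\to0$.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1}, let $h_0=u_0-\mu(\ln v_0)_x$ and
\[
\varepsilon:=\mu+\int_\R\eta\big(v_0,h_0\,|\,W^R(x,0)\big)dx .
\]
There is a constant $C$, independent of $\mu$ and of the data, such that for all $t\geq0$
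\begin{gather}
\int_\R\eta(v,h|W^{\rm inv}_X)\,dx\leq C\varepsilon,\qquad |X_i(t)-s_it|\leq C(\varepsilon+\sqrt{\varepsilon t}),\label{unif1}\\
\int_\R\eta(v,h|W^R)\,dx\leq C(\varepsilon+\sqrt{\varepsilon t}).\label{unif2}
\end{gather}
In particular, along any family of viscosities and data with $\varepsilon\to0$, we have $v\to v^R$ in $L^1_{\rm loc}(\R)$ and $h-u^R\to0$ in $L^2(\R)$, locally uniformly in time, and $u\to u^R$ in distributions.
\end{theorem}

A special case of Theorem \ref{thm1} is the impermeable wall problem of Matsumura and Mei \cite{MM}. The data need not be near a shock, and no shock has to be placed far from the wall.

\begin{theorem}\label{thm3}
Let $\gamma\geq1$, $\mu>0$, $v_+>0$ and $u_+<0$. Consider \eqref{ns} for $x>0$ with $u(0,t)=0$, and assume $(v_0-v_+,u_0-u_+)\in H^1(\R_+)$, $u_0(0)=0$ and $\inf v_0>0$. Define $v_*\in(0,v_+)$ by $(p(v_*)-p_+)(v_+-v_*)=u_+^2$, and let $(V_2,U_2)$ be the profile joining $(v_*,0)$ to $(v_+,u_+)$. Then there is a unique global strong solution, and
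\[
\sup_{x\geq0}\big|(v,u)(x,t)-(V_2,U_2)(x-X_2(t))\big|\to0\quad\text{as }t\to\infty
\]
for some $X_2\in C^1([0,\infty))$ with $\dot X_2(t)\to|u_+|/(v_+-v_*)$.
\end{theorem}

We do not claim a rate in \eqref{asym}, or that $X_i(t)-s_it$ has a limit. The proof uses the second equality in \eqref{h}, and so it is specific to the $\gamma$-law with constant viscosity.

\section{Proofs of the main results}

\subsection{Reformulation of the problem}
If $(v,u)$ solves \eqref{ns}, then $(v,u)(\mu x,\mu t)$ solves it with viscosity one. We therefore take $\mu=1$ and $\nu=1/\gamma$ until the proof of Theorem \ref{thm2}. Set
\begin{align*}
R_0&:=1+\int_\R\eta\big(v_0,h_0|W^R(x,0)\big)dx,\\
N_0&:=\|(v_0,u_0)-W^R(\cdot,0)\|+\|(v_{0x},u_{0x})\|+\|1/v_0\|_{L^\infty}.
\end{align*}
The letter $K$ denotes constants that depend on $\gamma$, $(v_\pm,u_\pm)$ and an upper bound for $N_0$. For instance, $R_0\leq K$. Neither $C$ nor $K$ depends on time.

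Let $J$ be the smallest interval containing $v_-$, $v_*$ and $v_+$. For $\bar v\in J$ we have $Q(v|\bar v)\geq\bar v^{1-\gamma}f(v/\bar v)$, because $\gamma\geq1$. With $w=p(v)/p(\bar v)=(v/\bar v)^{-\gamma}$, this gives
\begin{equation}\label{Q1}
\min\{|w-1|,1\}^2\leq CQ(v|\bar v),\qquad
w^{-1/\gamma}+|\ln w|\leq CQ(v|\bar v)\ \text{ if }|w-1|\geq\tfrac12,
\end{equation}
as well as $\min\{|v-\bar v|,|v-\bar v|^2\}\leq CQ(v|\bar v)$. The last bound and the identity
\[
Q(v|v_1)=Q(v|v_2)+Q(v_2|v_1)+(p(v_1)-p(v_2))(v-v_2)
\]
show that, for $v_1,v_2\in J$,
\begin{equation}\label{Q2}
\eta(v,h|v_1,h_1)\leq C\eta(v,h|v_2,h_2)+C|v_1-v_2|^2+C|h_1-h_2|^2 .
\end{equation}

We call a solution in $\cS(T)$ \emph{regular} if $(v_x,u_x)\in C([0,T];H^2)$. To a regular solution we attach a reference pressure $y(x,t)$ and a reference effective velocity $\bar h(x,t)$, and we write
\[
\bar v:=y^{-1/\gamma},\qquad w:=\frac{p(v)}{y},\qquad \omega(t):=\sup_{x\in\R}\min\{|w(x,t)-1|,1\}.
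\]
On $x\leq0$ the reference is built from the 1-wave as follows. On $x\geq0$ it is built from the 2-wave by \eqref{refl}, and every statement below about $x\leq0$ has a reflected counterpart.

\medskip
{\bf Case S} (the 1-wave is a shock). For $q\in[p_-,p_*]$, solve
\begin{equation}\label{flow}
\partial_tX(q,t)=-\frac{s}{q}\,p\big(v(X(q,t),t)\big),\qquad X(q,0)=-1-\frac{p_*-q}{p_*-p_-}.
\end{equation}
The functions $p$ and $p_x$ are bounded and continuous. Hence $X$ is $C^1$ on $[p_-,p_*]\times[0,T]$, and $X\leq-1$. The derivative $\xi:=\partial_qX$ satisfies
\[
\xi_t=-\frac{s\,p_x}{q}\,\xi+\frac{s\,p}{q^2},\qquad \xi(q,0)>0,
\]
so $\xi>0$. Let $y(\cdot,t)$ be the inverse of $X(\cdot,t)$, extended by $p_-$ to the left and by $p_*$ to the right. Set $\bar h:=\cH(y)$ and $X_1(t):=X(q_0,t)$. Then $y$ is Lipschitz continuous, and
\begin{equation}\label{transport}
y_t=s\,w\,y_x,\qquad y_x\geq0\qquad\text{a.e. in }x<0 .
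\end{equation}

{\bf Case R} (the 1-wave is a rarefaction). We smooth the wave by Burgers' equation, as in \cite{MN92}. Fix a smooth nondecreasing function $\beta$, equal to $\lambda(v_-)$ on $(-\infty,-2]$ and to $\lambda(v_*)$ on $[-1,\infty)$, such that $\beta'$ is first nondecreasing and then nonincreasing. Let $b$ solve $b_t+bb_x=0$ with $b(x,0)=b_0(x):=\beta(x/L)$. The constant $L\geq1$ will be fixed in Lemma \ref{lem-rar}. Define
\begin{equation}\label{rar}
\lambda(\bar v)=b,\qquad y=p(\bar v),\qquad \bar h=u_--\int_{v_-}^{\bar v}\lambda(r)dr .
\end{equation}
Then $\bar v_t=\bar h_x$, $\bar h_t=-y_x$, and $|y_x|=|\lambda(\bar v)|\,\bar h_x$.

On the characteristic issuing from $x_0$ we have $b_x=b_0'/(1+tb_0')$ and $b_{xx}=b_0''/(1+tb_0')^3$, with $b_0'$ and $b_0''$ evaluated at $x_0$. In particular $\|b_{xx}\|_{L^1}=2\|b_x\|_{L^\infty}$. Therefore, on $x\leq0$ and with $C$ independent of $L$,
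\begin{equation}\label{rar1}
\|y_x\|_{L^\infty}+\|y_x\|_{L^2}^2+\|y_{xx}\|_{L^1}\leq\frac{C}{L+t},\qquad \|y_{xx}\|_{L^\infty}\leq C .
\end{equation}
By comparison, $b$ lies between the centered fans issuing from $-L$ and $-2L$. Thus, with $W_1$ as in \eqref{comp},
\begin{equation}\label{rar2}
\|(\bar v,\bar h)-W_1\|_{L^1(\R_-)}+t\,\|(\bar v,\bar h)-W_1\|_{L^\infty(\R_-)}\leq CL .
\end{equation}

In both cases $(y,\bar h)=(p_*,u_*)$ for $|x|\leq1$. Moreover $\bar v\in J$, and $(y,\bar h)(\cdot,t)$ has supremum and total variation at most $C$. The estimates we shall prove are
\begin{gather}
\int_\R\eta(v,h|\bar v,\bar h)\,dx\leq CR_0,\label{A}\\
\|(v,1/v,u)\|_{L^\infty}+\|u-\bar h\|+\|(v_x,u_x)\|+\int_0^t\omega^4d\tau+\int_{(t-1)_+}^t\|u_{xx}\|^2d\tau\leq K,\label{B}
\end{gather}
and, in Case S,
\begin{gather}
X_1\leq-1,\qquad y(X_1(t),t)=q_0,\qquad \dot X_1(t)=-s\,w(X_1(t),t),\label{C1}\\
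\il m(y)\,dx\leq CR_0,\qquad |X_1(t)+st|\leq C\big(R_0+\sqrt{R_0t}\,\big),\label{C2}\\
\Big|\iint y\,(\varphi_t-s\varphi_x)\,dxdt\Big|\leq C\int\|(w-1)\varphi\|_{L^\infty_x}\,dt\label{C3}
\end{gather}
for every test function $\varphi$ supported in $\{x<0,\ t>0\}$.

\begin{theorem}\label{thm-ref}
Assume \eqref{data} and \eqref{novac}. Then \eqref{ns} has a unique global strong solution, and there is a pair $(y,\bar h)$ with the following properties.
\begin{itemize}
\item[(i)] The functions $v,u,y,\bar h$ are bounded and uniformly continuous on $\R\times[0,\infty)$. Estimates \eqref{A} and \eqref{B} hold for all $t\geq0$, and $\omega(t)\to0$ as $t\to\infty$.
\item[(ii)] In Case R, the pair is given on $x\leq0$ by \eqref{rar}.
\item[(iii)] In Case S, on $x\leq0$ the function $y(\cdot,t)$ is nondecreasing with values in $[p_-,p_*]$, and $\bar h=\cH(y)$. Moreover \eqref{C1}--\eqref{C3} hold with some $X_1\in C^1([0,\infty))$.
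\end{itemize}
\end{theorem}

We deduce this theorem from the next two propositions.

\begin{proposition}[Local existence]\label{prop-loc}
For data satisfying \eqref{data} there is a solution in $\cS(T_0)$, where $T_0>0$ depends only on $\gamma$, $(v_\pm,u_\pm)$ and an upper bound for $N_0$. For any $T>0$, a solution in $\cS(T)$ is unique, and it is regular if $(v_{0x},u_{0x})\in H^2$.
\end{proposition}

\begin{proposition}[A priori estimate]\label{prop-apr}
A regular solution on $[0,T]$ and its reference satisfy \eqref{A}, \eqref{B} and, in Case S, \eqref{C1}--\eqref{C3} on $[0,T]$. The functions $v,u,y,\bar h$ have a modulus of continuity on $\R\times[0,T]$ that depends only on the same quantities as $K$.
\end{proposition}

Proposition \ref{prop-loc} is the classical local theory (see \cite{Kanel,AKM,MN92}), and we do not repeat its proof. In the following lemmas $(v,u)$ is a regular solution on $[0,T]$. In Case S we set
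\begin{gather*}
\cG:=\int_{p_-}^{p_*}\frac{\nu}{q}\,f\Big(\frac{q\,m(q)\,\xi(q,t)}{\nu}\Big)dq,\qquad
\cE_1:=p_*\il\frac{\eta(v,h|\bar v,\bar h)}{y}\,dx+\frac{p_*}{s}\,\cG,\\
\cD_1:=\il\Big(\frac{w_x^2}{w}+(\sqrt w-1)^2y_x\Big)dx .
\end{gather*}
The functional $\cG\geq0$ measures how far $y$ is from solving \eqref{ode}. It is finite, and $\cG(0)\leq C$, because $\ln m$ is integrable by \eqref{m}. In Case R we set
\[
\cE_1:=\il\eta(v,h|\bar v,\bar h)\,dx,\qquad \cD_1:=\il\frac{w_x^2}{w}\,dx .
\]
Let $\cE_2,\cD_2$ be the corresponding quantities on $x\geq0$, and put
\[
\cE:=\cE_1+\cE_2,\qquad \cD:=\cD_1+\cD_2,\qquad \Phi(t):=(p-p_*)(u-u_*)\big|_{x=0}.
\]

We begin with the identity on which the paper rests.

\begin{lemma}\label{lem-shock}
In Case S, with $F(w):=w\int_1^wr^{-1/\gamma}dr-(w-1)$,
\begin{equation}\label{identity}
\frac{d\cE_1}{dt}+p_*\il\Big(\nu\frac{w_x^2}{w}+s|\bar v_x|F(w)+\frac{s\,w\,y_x}{2y^2}(h-\bar h)^2\Big)dx=-\Phi .
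\end{equation}
In particular, $\cE_1'+C^{-1}\cD_1\leq-\Phi$.
\end{lemma}
\begin{proof}
Write $\tilde h=h-\cH(y)$, and regard $E:=\eta(v,h|\cV(y),\cH(y))/y$ as a function of $(v,h,y)$. Then $\partial_vE=1-w$ and $\partial_hE=\tilde h/y$. Since $\partial_yQ(v|\cV(y))=v-\bar v$ and $\cH'=-1/s$,
\[
\partial_yE=\frac1{y^2}\int_{\bar v}^vp(r)dr-\frac{\tilde h^2}{2y^2}+\frac{\tilde h}{sy}
=\cV'(y)\int_1^wr^{-1/\gamma}dr-\frac{\tilde h^2}{2y^2}+\frac{\tilde h}{sy}.
\]
By \eqref{hyb}, we have $E_t=(1-w)u_x-\tilde h\,p_x/y+y_t\,\partial_yE$. Using $\cU(y)_x=s\bar v_x$, $p=wy$ and \eqref{transport}, we write the three terms as
\begin{align*}
(1-w)u_x&=\big[(1-w)(u-\cU(y))\big]_x+w_x(u-\cU(y))-s\bar v_x(w-1),\\
-\frac{\tilde h\,p_x}{y}&=-w_x\tilde h-\frac{w\,y_x}{y}\tilde h,\\
y_t\,\partial_yE&=s\bar v_x\,w\int_1^wr^{-1/\gamma}dr-\frac{s\,w\,y_x}{2y^2}\tilde h^2+\frac{w\,y_x}{y}\tilde h .
\end{align*}
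The last terms of the second and third lines cancel. Furthermore, \eqref{h} gives
\[
u-\cU(y)-\tilde h=m(y)-\nu\frac{y_x}{y}-\nu\frac{w_x}{w}.
\]
Since $\bar v_x\leq0$, the sum of the three lines is
\begin{equation}\label{local}
E_t+\big[(w-1)(u-\cU(y))\big]_x+\nu\frac{w_x^2}{w}+s|\bar v_x|F(w)+\frac{s\,w\,y_x}{2y^2}\tilde h^2
=w_x\Big(m(y)-\nu\frac{y_x}{y}\Big).
\end{equation}

The right-hand side vanishes outside $[X(p_-,t),X(p_*,t)]$. Inside this interval we use the variable $q=y(x,t)$, for which $y_x=1/\xi$ and $dx=\xi\,dq$. Equation \eqref{flow} says that $X_t=-s\,w(X,t)$, so $\xi_t=-s\,w_x\,\xi$. Hence
\begin{equation}\label{Gdot}
\frac{d\cG}{dt}=\int_{p_-}^{p_*}\Big(m(q)-\frac{\nu}{q\,\xi}\Big)\xi_t\,dq=-s\il w_x\Big(m(y)-\nu\frac{y_x}{y}\Big)dx .
\end{equation}
Both $E$ and the flux in \eqref{local} are locally Lipschitz. The flux tends to zero as $x\to-\infty$ and equals $\Phi/p_*$ at $x=0$. Integrating \eqref{local} and using \eqref{Gdot}, we obtain \eqref{identity}.

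Finally, $\int_1^wr^{-1/\gamma}dr\geq\ln w$ for all $w>0$. Thus
\[
F(w)\geq w\ln w-w+1\geq(\sqrt w-1)^2 .
\]
Together with $|\bar v_x|\geq C^{-1}y_x$, this proves the last assertion.
\end{proof}

For a rarefaction there are error terms. We must estimate them without any pointwise bound on $v$.

\begin{lemma}\label{lem-rar}
In Case R, one can fix $L$, depending only on $\gamma$ and $(v_\pm,u_\pm)$, so that
\[
\frac{d\cE_1}{dt}+C^{-1}\cD_1\leq-\Phi+C\ell(t)\,\omega(t)+\frac{C\cE_1}{(1+t)^2},\qquad \ell(t):=\frac{\ln(2+t)}{1+t}.
\]
\end{lemma}
\begin{proof}
Write $\eta=\eta(v,h|\bar v,\bar h)$. By \eqref{hyb} and the equations for $(\bar v,\bar h)$,
\[
\eta_t=(y-p)u_x+p'(\bar v)\bar h_x(v-\bar v)-(h-\bar h)(p-y)_x .
\]
Since $u-h=-\nu p_x/p$, this becomes
\[
\eta_t+\big[(p-y)(u-\bar h)\big]_x+\bar h_x\,\pi+\nu(p-y)_x\frac{p_x}{p}=0,
\]
where
\[
\pi:=p-y-p'(\bar v)(v-\bar v)=y\big[w-1+\gamma(w^{-1/\gamma}-1)\big]\geq y f(w).
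\]
We insert $p=wy$ and integrate over $x<0$ to get
\begin{equation}\label{rid}
\cE_1'+\Phi+\il\Big(\bar h_x\pi+\nu y\frac{w_x^2}{w}\Big)dx
=\nu\il(1-w)\frac{y_x^2}{y}dx-\nu\il y_x\Big(2-\frac1w\Big)w_x\,dx .
\end{equation}
Because $1-w\leq\omega$, the first term on the right is at most $C\omega/(1+t)$ by \eqref{rar1}. We split the second integral at $w=2$.

On $\{w>2\}$ we have $w\leq Cf(w)$, and $y_x^2\leq CL^{-1}\bar h_x$ by \eqref{rar1}. There
\[
\nu\Big|y_x\Big(2-\frac1w\Big)w_x\Big|\leq\frac{\nu}{2}\,y\frac{w_x^2}{w}+2\nu\frac{w\,y_x^2}{y}
\leq\frac{\nu}{2}\,y\frac{w_x^2}{w}+\frac CL\,\bar h_x\pi,
\]
with $C$ independent of $L$. We fix $L\geq C$, so that this part is absorbed by the left side of \eqref{rid}.

Since $y_x$ has compact support in $x<0$, the contribution of $\{w\leq2\}$ equals
\[
\nu\il y_{xx}\,g(\min\{w,2\})\,dx,\qquad g(r):=2(r-1)-\ln r .
\]
Where $w\geq\frac12$, we have $|g(\min\{w,2\})|\leq C\omega$. If $w<\frac12$ at some point, then $\omega\geq\frac12$. At such a point, with $\Lambda=(2+t)^2$, \eqref{Q1} gives
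\[
|g(w)|\leq2+\gamma\ln\Lambda+\frac{\gamma\,w^{-1/\gamma}}{\Lambda}\leq C\omega\ln(2+t)+\frac{CQ(v|\bar v)}{(1+t)^2}.
\]
The $L^1$ and $L^\infty$ bounds for $y_{xx}$ in \eqref{rar1} now finish the proof.
\end{proof}

Adding the two half lines gives the basic estimate.

\begin{lemma}\label{lem-basic}
For $0\leq t\leq T$,
\[
\cE(t)+\int_0^t\cD\,d\tau\leq CR_0,\qquad \int_0^t\omega^4d\tau\leq CR_0^2 .
\]
\end{lemma}
\begin{proof}
Let $\psi=\min\{|w-1|,1\}$. Then $\|\psi\|^2\leq C\cE$ by \eqref{Q1}, and $\psi_x^2\leq2w_x^2/w$ a.e. Thus
\begin{equation}\label{omega}
\omega^4\leq4\|\psi\|^2\|\psi_x\|^2\leq C\cE\cD .
\end{equation}
The flux $\Phi$ changes sign under \eqref{refl}, so it cancels when the inequalities for $\cE_1$ and $\cE_2$ are added. For every wave pattern we obtain
\[
\cE'+C^{-1}\cD\leq C\ell\,(\cE\cD)^{1/4}+C(1+t)^{-2}\cE .
\]
By Young's inequality, $\cE'+C^{-1}\cD\leq C\ell^{4/3}(1+\cE)$, and $\ell^{4/3}$ is integrable on $(0,\infty)$. At $t=0$ the reference agrees with $W^R$ outside a fixed interval, so $\cE(0)\leq CR_0$ by \eqref{Q2}. Gronwall's inequality and \eqref{omega} give the two bounds.
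\end{proof}

Next we show that the reference layer can neither spread out nor collapse.

\begin{lemma}\label{lem-layer}
In Case S, \eqref{C2} holds, and
\begin{equation}\label{modulus}
X(q+d,t)-X(q,t)\geq d\,e^{-CR_0/d}\qquad\text{for }p_-\leq q<q+d\leq p_* .
\end{equation}
In all cases,
\begin{equation}\label{move}
\|(y,\bar h)(t)-(y,\bar h)(\tau)\|_{L^1(\R)}\leq K\qquad\text{for }|t-\tau|\leq1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $r=q\,m\,\xi/\nu$. Since $r\leq2f(r)+2$,
\[
\il m(y)\,dx=\int_{p_-}^{p_*}m\,\xi\,dq\leq C(1+\cG)\leq CR_0 .
\]
Since $-\ln\xi\leq f(r)+C$, we also have $\int_q^{q+d}\ln\xi\geq-CR_0$. Jensen's inequality then gives \eqref{modulus}.

From $|w-1|\leq(\sqrt w-1)^2+2|\sqrt w-1|$ we get
\[
\int_{p_-}^{p_*}|X_t+s|\,dq=s\il|w-1|\,y_x\,dx\leq C(\cD+\cD^{1/2}).
\]
Hence, for $\tau\leq t$,
\begin{equation}\label{drift}
\int_{p_-}^{p_*}\big|X(q,t)-X(q,\tau)+s(t-\tau)\big|\,dq\leq C\big(R_0+\sqrt{R_0(t-\tau)}\,\big).
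\end{equation}
By \eqref{m},
\[
\int_{p_-}^{p_*}|X(q,t)-X_1(t)|\,dq=\il\min\{y-p_-,p_*-y\}\,dx\leq C\il m(y)\,dx\leq CR_0 .
\]
This and \eqref{drift} with $\tau=0$ complete the proof of \eqref{C2}.

In Case S, $\|y(t)-y(\tau)\|_{L^1(\R_-)}=\int|X(q,t)-X(q,\tau)|\,dq$, so \eqref{move} follows from \eqref{drift}. In Case R it follows from $\|b_t\|_{L^1}\leq C$.
\end{proof}

So far only $h$ has been controlled. We now recover the velocity and the first derivative of $v$.

\begin{lemma}\label{lem-v}
For $0\leq t\leq T$,
\[
K^{-1}\leq v\leq K,\qquad \|u-\bar h\|+\|v_x\|+\int_{(t-1)_+}^t\|u_x\|^2d\tau\leq K .
\]
\end{lemma}
\begin{proof}
Fix $\tau\in[0,T)$ and let $I=[\tau,\min\{\tau+1,T\}]$. Let $(\hat y,\hat u)(x)$ be the convolution of $(y,\bar h)(\cdot,\tau)$ with a fixed nonnegative mollifier, and put $\hat v=\hat y^{-1/\gamma}\in J$. The first two derivatives of $(\hat y,\hat u)$ have compact support and are bounded by $C$ in $L^1\cap L^\infty$. By \eqref{move} and the bound on the total variation,
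\begin{equation}\label{frozen}
\|(\hat v,\hat u)-(\bar v,\bar h)(t)\|\leq K\qquad\text{for }t\in I .
\end{equation}
Define
\[
A:=\int_\R\eta(v,u|\hat v,\hat u)dx,\quad B:=\int_\R\eta(v,h|\hat v,\hat u)dx,\quad
\Pi:=\int_\R\frac{p_x^2}{p}dx,\quad Z:=1+\|u-\bar h\|^2 .
\]
Lemma \ref{lem-basic}, \eqref{Q2} and \eqref{frozen} show that $B\leq K$ and $K^{-1}Z\leq1+A\leq KZ$ on $I$.

{\bf Step 1}. Estimate of the pressure. By \eqref{hyb}, \eqref{h} and integration by parts,
\[
B'+\nu\Pi=-\int_\R(p-\hat y)\hat u_x\,dx-\int_\R(h-\hat u)\hat y_x\,dx-\nu\int_\R\hat y_{xx}\ln p\,dx .
\]
Since $|\ln p|\leq C+CQ(v|\bar v)$ by \eqref{Q1}, it follows that
\begin{equation}\label{Bdot}
B'+\nu\Pi\leq C\|p\|_{L^\infty}+K .
\end{equation}
For $\Lambda\geq C$, \eqref{Q1} also shows that the set $\{x:p>\Lambda\}$ has measure at most $K/\ln\Lambda$. Integrating $|(\sqrt p)_x|$ over this set, we find
\[
\|p\|_{L^\infty}\leq2\Lambda+\frac{K}{\ln\Lambda}\,\Pi .
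\]
We choose $\Lambda$ so large that the last term can be absorbed in \eqref{Bdot}. Integration over $I$ yields
\begin{equation}\label{Pi}
\int_I\big(\Pi+\|p\|_{L^\infty}\big)dt\leq K .
\end{equation}

{\bf Step 2}. Growth over a unit time interval. By \eqref{ns},
\[
A'+\int_\R\frac{u_x^2}{v}dx=-\int_\R(p-\hat y)\hat u_x\,dx-\int_\R(u-\hat u)\hat y_x\,dx+\int_\R\frac{\hat u_xu_x}{v}dx .
\]
As $1/v\leq1+p$, we get $A'+\frac12\int u_x^2/v\,dx\leq A+C(1+\|p\|_{L^\infty})$. With \eqref{Pi} this gives
\begin{equation}\label{growth}
\sup_IZ+\int_I\int_\R\frac{u_x^2}{v}\,dxdt\leq KZ(\tau).
\end{equation}
The constants in \eqref{Pi} and \eqref{growth} do not depend on $\tau$.

{\bf Step 3}. Uniform bounds. By Lemma \ref{lem-basic}, there is an integer $1\leq n\leq K$ such that the set of times with $\omega>\frac12$ has measure at most $n/2$. Let $t\geq n$. By \eqref{Pi}, $\int_{t-n}^t\Pi\leq nK$. Hence some $t'\in[t-n,t]$ satisfies both $\omega(t')\leq\frac12$ and $\Pi(t')\leq2K$. At this time $p\geq y/2\geq C^{-1}$, and therefore
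\[
\|u-h\|^2=\nu^2\int_\R\frac{p_x^2}{p^2}\,dx\leq K .
\]
Since $\|h-\bar h\|\leq K$, we have $Z(t')\leq K$. If $t<n$, the same bound holds with $t'=0$. Applying \eqref{growth} at most $n$ times, we conclude that $Z(t)\leq K$ for every $t$.

It follows that $\|(\ln v)_x\|=\|u-h\|\leq K$. By \eqref{Q1}, every point lies within distance $K$ of a point where $|w-1|\leq\frac12$, and there $|\ln v|\leq C$. Thus $|\ln v|\leq K$ everywhere, as in \cite{Kanel}. The bounds for $v_x$ and $u_x$ now follow, the latter from \eqref{growth}.
\end{proof}

\begin{lemma}\label{lem-u}
For $0\leq t\leq T$,
\[
\|u\|_{L^\infty}+\|u_x\|+\int_{(t-1)_+}^t\big(\|u_{xx}\|^2+\|u_t\|^2\big)d\tau\leq K .
\]
\end{lemma}
\begin{proof}
Multiply the second equation of \eqref{ns} by $-u_{xx}$. By Lemma \ref{lem-v},
\[
\frac12\frac d{dt}\|u_x\|^2+\int_\R\frac{u_{xx}^2}{v}dx=\int_\R\Big(p_x+\frac{u_xv_x}{v^2}\Big)u_{xx}\,dx
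\leq K\big(1+\|u_x\|^{1/2}\|u_{xx}\|^{1/2}\big)\|u_{xx}\| .
\]
Hence $\frac d{dt}\|u_x\|^2+K^{-1}\|u_{xx}\|^2\leq K(1+\|u_x\|^2)$. Lemma \ref{lem-v} bounds the integral of the right side over $[(t-1)_+,t]$, and this interval contains a time at which $\|u_x\|\leq K$. Integrating from that time, we get $\|u_x(t)\|\leq K$. A second integration gives the bound for $u_{xx}$, and the equation gives the bound for $u_t$. Finally, every unit interval in $x$ contains a point where $|u-\bar h|\leq K$, so $|u|\leq K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-apr}]
Estimates \eqref{A}, \eqref{B} and \eqref{C2} are contained in Lemmas \ref{lem-basic}--\ref{lem-u}. Property \eqref{C1} holds by construction. Estimate \eqref{C3} follows from $y_t-sy_x=s(w-1)y_x$ and $\il y_x\,dx=p_*-p_-$.

The bounds for $(v_x,u_x)$ and for $(v_t,u_t)=(u_x,u_t)$ show that $(v,u)$ is H\"older continuous with constant $K$, with exponent $\frac12$ in $x$ and $\frac14$ in $t$. In Case R the reference is Lipschitz with constant $C$. In Case S, \eqref{modulus} gives a modulus of continuity for $y$ in $x$. It also gives one in $t$, because the curves \eqref{flow} have speed at most $K$.
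\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ref}]
Suppose first that $(v_{0x},u_{0x})\in H^2$. By \eqref{B} and the equations, the quantity $N_0$ evaluated on $(v,u)(\cdot,t)$ is at most $K(1+t)$. Hence Proposition \ref{prop-loc} extends the regular solution to all times.

For general data, let $(v_0^j,u_0^j)$ be mollifications of $(v_0,u_0)$. The differences tend to zero in $H^1$, so $N_0^j$ is bounded and $R_0^j\to R_0$. By Proposition \ref{prop-apr} and the Arzel\`a--Ascoli theorem, a subsequence of $(v^j,u^j,y^j,\bar h^j)$ and of the curves $X_i^j$ converges locally uniformly. The limits $v,u,y,\bar h$ are bounded and uniformly continuous. For each $t$, the functions $v^j_x$, $u^j_x$ and $h^j$ converge weakly in $L^2_{\rm loc}$.

Monotonicity, \eqref{C1} and \eqref{C3} pass to the limit directly. So do \eqref{A}, \eqref{B} and \eqref{C2}, by Fatou's lemma and weak lower semicontinuity. The limit solves \eqref{ns}, with $v_t\in L^2((0,T);H^1)$ and $u_t,u_{xx}\in L^2((0,T);L^2)$ for every $T$. It therefore belongs to $\cS(T)$, and it is unique by Proposition \ref{prop-loc}. Finally, $\omega$ is uniformly continuous and $\omega^4$ is integrable, so $\omega(t)\to0$.
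\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
Existence, uniqueness and the uniform bounds are part of Theorem \ref{thm-ref}. Since $\omega\to0$, we have $\sup_x|v-\bar v|\to0$, and \eqref{C1} gives $\dot X_i\to s_i$ for each shock. It remains to prove \eqref{asym}. Write $W_X^{\rm vis}=(v^X,u^X)$.

{\bf Step 1}. The shape of the layer. Assume Case S and let $t_n\to\infty$. Along a subsequence, the functions $(v,u,y)(x+X_1(t_n),t+t_n)$ converge locally uniformly on $\R^2$ to a limit $(v_\infty,u_\infty,y_\infty)$. This limit solves \eqref{h}--\eqref{hyb} in distributions, and $p(v_\infty)=y_\infty$. As $X_1(t_n)\to-\infty$, only the region $x<0$ contributes to it.

By \eqref{C3}, $y_\infty=Y(x+st)$ for a continuous nondecreasing function $Y$ with $Y(0)=q_0$. By \eqref{B} and \eqref{C2}, both $Y'$ and $m(Y)$ belong to $L^2(\R)$. The first equation of \eqref{hyb} gives $u_\infty=\cU(Y)+a(t)$ for some function $a$. By \eqref{B},
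\[
u_\infty-\cH(Y)=a(t)-m(Y)
\]
is square integrable in $x$, so $a=0$. The second equation of \eqref{hyb} now says that
\[
\cU(Y)+\nu\frac{Y'}{Y}-\cH(Y)=\nu\frac{Y'}{Y}-m(Y)
\]
is constant. This function is in $L^2(\R)$, so it vanishes. Thus $Y$ solves \eqref{ode}, and $Y=P$.

The limit does not depend on the sequence. Hence, as $t\to\infty$,
\begin{equation}\label{near}
(v,u,y)(x+X_1(t),t)\to(V_1,U_1,P)(x)\quad\text{locally uniformly in }x .
\end{equation}
On $x\leq0$ the function $y$ is monotone with values in $[p_-,p_*]$, and $P$ has limits $p_-$ and $p_*$. Therefore
\begin{equation}\label{yP}
\sup_{x\leq0}|y(x,t)-P(x-X_1(t))|\to0 .
\end{equation}

{\bf Step 2}. Convergence of $v$. On $x\leq0$ we have $W_2\to(v_*,u_*)$ uniformly, because the 2-wave moves to the right. So \eqref{yP} in Case S, or \eqref{rar2} in Case R, gives $\sup_{x\leq0}|\bar v-v^X|\to0$. The same holds on $x\geq0$, and thus $\sup_x|v-v^X|\to0$.

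{\bf Step 3}. Convergence of $u$. Suppose that $|u-u^X|(x_n,t_n)\geq\delta>0$ with $t_n\to\infty$. By \eqref{near} and its reflected version, $|x_n-X_i(t_n)|\to\infty$ for each shock. Along a subsequence, $W^{\rm vis}_X(x+x_n,t+t_n)$ then converges locally uniformly to a constant state $(v_c,u_c)$.

By \eqref{rar2}, \eqref{yP} and $m(p_-)=m(p_*)=0$, the same translates of $\bar h$ converge to $u_c$. By Step 2, those of $v$ converge to $v_c$. Along a further subsequence, those of $u$ converge locally uniformly to some $u_\infty$, which is independent of $x$ because $v_t=u_x$. But $u_\infty-u_c$ is square integrable in $x$ by \eqref{B}. Hence $u_\infty=u_c$, which contradicts the choice of $(x_n,t_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mu=1$, so that $\varepsilon=R_0$. In Case S, monotonicity, \eqref{C1} and \eqref{m} give $|(\bar v,\bar h)-W_X^{\rm inv}|\leq Cm(y)$ on $x\leq0$. Using \eqref{C2} in this case and \eqref{rar2} in Case R, we find
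\[
\|(\bar v,\bar h)-W_X^{\rm inv}\|^2\leq CR_0 .
\]
Now \eqref{unif1} follows from \eqref{A}, \eqref{Q2} and \eqref{C2}. Since $\|W^{\rm inv}_X-W^R\|^2\leq C\sum_i|X_i(t)-s_it|$, another application of \eqref{Q2} gives \eqref{unif2}.

For general $\mu$, we apply these estimates to $(v,u)(\mu x,\mu t)$, for which $R_0=\varepsilon/\mu$, at time $t/\mu$. Multiplying them by $\mu$ gives \eqref{unif1} and \eqref{unif2} with the same constant.

The convergence of $v$ and $h$ as $\varepsilon\to0$ is immediate from \eqref{unif2}. By \eqref{Q1}, $\ln v$ stays bounded in $L^1_{\rm loc}$. Since $\mu\leq\varepsilon$, it follows that $u-h=\mu(\ln v)_x\to0$ in distributions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Extend $v_0$ evenly and $u_0$ oddly. The extended data satisfy \eqref{data} with $(v_-,u_-)=(v_+,-u_+)$. Since $u_+<0$, condition \eqref{novac} holds, and $W^R$ consists of two shocks with middle state $(v_*,0)$. By uniqueness, the solution given by Theorem \ref{thm1} is invariant under \eqref{refl}, so $u(0,t)=0$. Conversely, every strong solution of the wall problem extends by \eqref{refl} to a strong solution on $\R$, which proves uniqueness in the half space. Restricting \eqref{asym} to $x\geq0$, where $W_1\to(v_*,0)$ uniformly, completes the proof.
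\end{proof}

\end{document}
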